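\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\hyp{\mathbb H}
\newcommand\fp{\mathfrak p}
\newcommand\fk{\mathfrak k}
\newcommand\len{\operatorname{len}}
\newcommand\flux{\operatorname{flux}}
\newcommand\bs{\backslash}
\newcommand\db{$\tilde d$-bounded}

\title{Bounded Primitives of 2-Forms in Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

Gromov conjectured in \cite{gromov2} that a degree two real cohomology class
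of a closed manifold is bounded whenever it is \db, that is, whenever it has a
bounded primitive on the universal cover. Frigerio and Sisto \cite{fs} verified
this for several families of fundamental groups. Ascari and Milizia \cite{am}
showed that it fails in general. We decide the conjecture for locally symmetric
spaces and for manifolds of nonpositive curvature.

\begin{Theorem}\label{main1}
On a closed locally symmetric space $M$ of nonpositive curvature, every
\db\ class in $H^2(M;\R)$ is bounded. Suppose moreover that $M=\Gamma\bs X$,
where $X$ is of noncompact type and rank at least two and $\Gamma$ is an
irreducible lattice in $G=\operatorname{Isom}(X)^\circ$. Then the \db\ classes
are exactly the classes of the $G$-invariant $2$-forms.
\end{Theorem}

The proof also identifies the extensions that occur in the rigidity theorem of
Kleiner and Leeb \cite{kl}.

\begin{Theorem}\label{main2}
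Let $X$ be a symmetric space of noncompact type with no factor of rank one, let
$G=\operatorname{Isom}(X)^\circ$, and let $\Lambda$ be a finitely generated
group quasi-isometric to $X\times\R^n$. Then $\Lambda$ has a finite index
subgroup $\Lambda_1$, with a finite normal subgroup $\Theta$, such that
$\Lambda_1/\Theta$ is a uniform lattice in a connected Lie group which is a
central extension of $G$ by $\R^n$. If no factor of $X$ is Hermitian, we can
arrange that $\Lambda_1/\Theta\cong\Gamma\times\Z^n$ with $\Gamma$ a uniform
lattice in $G$.
\end{Theorem}

Nonpositive curvature alone is not enough.

\begin{Theorem}\label{main3}
For every $n\geq4$ there is a closed Riemannian $n$-manifold of nonpositive
sectional curvature with a degree two class that is \db\ but not bounded.
\end{Theorem}

By \cite{fs}, there is no such example in dimension three or less.

\section{Introduction}

After \cite{am}, the problem is to find out where Gromov's conjecture holds.
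Wienhard \cite[Question 8]{wienhard} and Blank
\cite[Question 6.3.10]{blank} ask this in terms of $\ell^\infty$-cohomology,
and Neumann and Reeves \cite{nr} raise the corresponding question for central
extensions. The equivalences are explained in \cite{fs}. The positive results
of \cite{fs} cover amenable groups, groups hyperbolic relative to amenable
subgroups, right-angled Artin groups, $3$-manifold groups, and certain products
and amalgams. They are obtained by controlling the part of $H_2$ that comes
from amenable subgroups. For a lattice of higher rank, that approach would
require knowing the homology classes of the compact flats. Our argument does
not use compact flats.

Two parts of Theorem \ref{main1} were known. For irreducible lattices of higher
rank, Burger and Monod \cite{bm} showed that the \emph{bounded} classes are the
invariant ones. In rank at least three, \emph{every} degree two class is
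invariant, by the vanishing theorems in \cite[Chapters V and VII]{bw}. The new
case is therefore rank two, where non-invariant classes are plentiful. We say
nothing about non-uniform lattices or about classes of higher degree.

The paper begins with some preparation.
\begin{itemize}
\item Section \ref{examples} gives examples to which Theorem \ref{main1}
applies.
\item Section \ref{review} reviews bounded primitives and their linear
isoperimetric inequality, and lists the facts about symmetric spaces that we
use.
\end{itemize}

For Theorem \ref{main1}, we start with a harmonic form $\omega$ that satisfies
a linear isoperimetric inequality. There are three steps.
\begin{enumerate}
\item (Section \ref{flats}) Averaging the translates of $\omega$ against a
function on $\Gamma\bs G$ gives closed forms $\Omega_w$ on $X$ that decay
exponentially. In rank two, the isoperimetric inequality forces their integrals
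over all flats to vanish.
\item (Section \ref{building}) We construct an equivariant primitive for such
forms, by integrating over Weyl sectors. The only obstructions come from cycles
in the Tits building, and these are the integrals over flats.
\item (Section \ref{proof1}) Since $\omega$ is coclosed, an equivariant
primitive can exist only if $\omega$ is invariant.
\end{enumerate}
The first step is a borderline estimate. The flux of $\omega$ through a random
flat square of side $T$ has root mean square $O(T)$ in any case, once the
invariant part is removed, and this is the order of the perimeter. We have to
improve it to $o(T)$. Theorem \ref{main2} is deduced in Section \ref{proof2}.

For Theorem \ref{main3} there are two steps.
\begin{enumerate}
\item (Section \ref{manifold}) We glue two flat torus bundles over a pair of
pants, and find a class that takes unbounded values on surfaces of genus two.
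\item (Section \ref{proof3}) We build a primitive one block at a time in the
universal cover. A slope is halved whenever the direction of gluing changes,
and this keeps the primitive bounded.
\end{enumerate}
The use of a class dual to a cylinder, tested against surfaces of genus two, is
taken from \cite{am}. The group in that paper is CAT(0), and a closed
aspherical counterexample is derived from it there. To our knowledge no example
with a Riemannian metric of nonpositive curvature has appeared. By Theorem
\ref{main1} and rank rigidity \cite{ballmann,bsp}, the universal cover of any
such example has a non-symmetric de Rham factor of rank one.

\part{Locally Symmetric Spaces}

\section{Examples}\label{examples}

\subsection{Invariant Classes}
An invariant $2$-form on a symmetric space of noncompact type is a linear
combination of the K\"ahler forms of its irreducible Hermitian factors. Its
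integrals over geodesic triangles are uniformly bounded \cite{dupont}, so it
defines a bounded class on every closed quotient. There is no nonzero invariant
$2$-form on $SL_3(\R)/SO(3)$. Theorem \ref{main2} thus says that a group
quasi-isometric to $SL_3(\R)/SO(3)\times\R$ is, up to finite index and finite
kernel, the product of a lattice with $\Z$.

\subsection{Non-Invariant Classes}
Let $M$ be the quotient of $\hyp^2\times\hyp^2$ by a torsion-free irreducible
uniform lattice in $PSL_2(\R)^2$. Then $\chi(M)>0$ and
$b_2(M)\geq\chi(M)-2$, so $b_2$ is arbitrarily large on finite covers. The
invariant classes always form a plane. By Theorem \ref{main1}, no class outside
this plane is \db. Non-invariant degree two classes for lattices in simple
groups, such as $SO(2,n)$, are constructed in \cite{mr}.

The second statement of Theorem \ref{main1} needs both the rank and the
irreducibility hypotheses. On a closed hyperbolic $3$-manifold every degree two
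class is bounded, and no nonzero one is invariant. These classes stay bounded
when pulled back to a product of two such manifolds.

\section{A Review of Bounded Primitives and Symmetric Spaces}\label{review}

\subsection{Three Properties of a Class}
Let $M$ be a closed aspherical Riemannian manifold, $\omega$ a closed $2$-form
on $M$, and $\tilde\omega$ its lift to the universal cover $\tilde M$. Paths
are always piecewise smooth. For a loop $c$ in $\tilde M$, we write $\flux(c)$
for the integral of $\tilde\omega$ over any disc bounded by $c$.

\begin{definition}
The class $[\omega]\in H^2(M;\R)$ is
\begin{enumerate}
\item \emph{bounded} if it is represented by a bounded singular cocycle;
\item \emph{\db} if $\tilde\omega=d\alpha$ for a smooth $1$-form $\alpha$ of
bounded norm;
\item \emph{isoperimetric} if there is a constant $C$ with
$|\flux(c)|\leq C\len(c)$ for all loops $c$ in $\tilde M$.
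\end{enumerate}
\end{definition}

None of these depends on the metric or on the representative $\omega$. Bounded
classes are \db\ (see \cite{sikorav}), and \db\ classes are isoperimetric by
Stokes' theorem. Each property is preserved under pullback by smooth maps of
closed aspherical manifolds. By transfer, a class is bounded if its pullback to
a finite cover is bounded.

\begin{lemma}\label{products}
Every isoperimetric class on $M_1\times\dots\times M_k$ is a sum of pullbacks of
isoperimetric classes on the factors.
\end{lemma}

\begin{proof}
Large squares in the plane show that an isoperimetric class on a $2$-torus is
zero. So the given class vanishes on every torus $c_i\times c_j$, where $c_i$
and $c_j$ are loops in different factors. Hence it has no K\"unneth component
in $H^1(M_i)\otimes H^1(M_j)$. Its component in $H^2(M_i)$ is its restriction to
a slice, which is isoperimetric.
\end{proof}

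The isoperimetric inequality already gives a rough form of bounded primitive.
The construction below is the continuous version of the maximizing words of
Neumann and Reeves \cite{nr}; compare also \cite{sikorav}.

\begin{lemma}[Maximizing Paths]\label{maximizing}
Suppose that $[\omega]$ is isoperimetric with constant $C$, and let $\beta$ be
any smooth primitive of $\tilde\omega$. There is a continuous function $m$ on
$\tilde M$ such that, for every path $c$ from $x$ to $y$,
\[
\Bigl|\int_c\beta-m(y)+m(x)\Bigr|\leq C\len(c).
\]
\end{lemma}

\begin{proof}
Fix $o\in\tilde M$. Let $m(x)$ be the supremum of $\int_c\beta-C\len(c)$ over
paths $c$ from $o$ to $x$. If $c_0$ is one such path, the isoperimetric
inequality for $cc_0^{-1}$ bounds the supremum by
$\int_{c_0}\beta+C\len(c_0)$. Appending a path $c$ from $x$ to $y$ gives
$m(y)\geq m(x)+\int_c\beta-C\len(c)$. Reversing $c$ gives the opposite bound.
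In particular $m$ is locally Lipschitz.
\end{proof}

\subsection{The Tits Building}

\begin{notation}
Until the end of Section \ref{proof1}, $X=G/K$ is a symmetric space of
noncompact type and rank $r\geq2$, with $G=\operatorname{Isom}(X)^\circ$. The
point fixed by $K$ is $o$, and $\mathfrak g=\fk\oplus\fp$ is the Cartan
decomposition, with $\fp=T_oX$. A \emph{flat} is a maximal flat.
\end{notation}

Let $\Delta$ be the Tits building of $X$, realized in the visual boundary; see
\cite{eberlein2}. It is a simplicial complex of dimension $r-1$ whose apartments
are the boundaries of flats. We need the following standard facts.
\begin{itemize}
\item The vertices form finitely many $G$-orbits, as do the oriented edges, and
$K$ is transitive on each orbit. So both sets are compact.
\item Given a simplex and a point $x\in X$, some flat through $x$ has the
simplex in its boundary. Adjacent vertices make an angle of at most $\pi/2$.
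\item Any two vertices lie in an apartment. So they are joined by an edge path
of uniformly bounded length.
\end{itemize}

\begin{theorem}[Solomon--Tits; see {\cite[Theorems 4.73 and 4.127]{ab}}]
\label{st}
If $r=2$, every simplicial $1$-cycle in $\Delta$ is a sum of oriented
apartments. If $r\geq3$, every simplicial $1$-cycle is a boundary.
\end{theorem}

\subsection{Decay of Matrix Coefficients}
Let $\Gamma<G$ be a torsion-free irreducible uniform lattice, and give
$\Gamma\bs G$ its invariant probability measure. Let $\pi$ be the representation
$(\pi(g)w)(h)=w(hg)$ on $L^2(\Gamma\bs G)$. Since $\Gamma\bs G$ is compact, the
orthogonal complement of the constants is a Hilbert sum of irreducible
subrepresentations. Let $V$ be one of them, $p_V$ the orthogonal projection onto
it, and $V^\infty$ its Fr\'echet space of smooth vectors. The map $p_V$ takes
smooth functions to $V^\infty$ and commutes with $G$ and $\mathfrak g$.

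By Moore's ergodicity theorem \cite[Theorem 2.2.6]{zimmer}, no noncompact closed
subgroup of $G$ fixes a nonzero vector of $V$. In particular $G$ acts faithfully
on $V$, so the following applies.

\begin{theorem}[{\cite[Theorem 3.1]{ks}}]\label{decay}
Let $(\pi,V)$ be an irreducible unitary representation of $G$ with discrete
kernel. There are $\epsilon>0$ and a continuous norm $\|\cdot\|_*$ on $V^\infty$
such that
\[
|\langle\pi(g)v,w\rangle|\leq e^{-\epsilon d(o,go)}\|v\|_*\|w\|_*
\qquad(g\in G,\ v,w\in V^\infty).
\]
\end{theorem}

Here $\|\cdot\|_*$ is a multiple of a Sobolev norm for $K$. The estimate is
stated in \cite{ks} on a Weyl chamber, and it extends to $G$ by the Cartan
decomposition.

\section{Flux Through Flats}\label{flats}

\subsection{Averaged Forms}
Let $\omega$ be a closed $2$-form on $\Gamma\bs X$. For $h\in G$, the form
$h^*\tilde\omega$ depends only on the coset $\Gamma h$. For $Y,Y'\in\fp$ we
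define a smooth function on $\Gamma\bs G$ by
\[
\omega(Y,Y')(h)=(h^*\tilde\omega)_o(Y,Y').
\]
Fix $V$ as above. For $w\in V^\infty$ we define a smooth closed complex
$2$-form on $X$ by
\[
\Omega_w=\int_{\Gamma\bs G}(h^*\tilde\omega)\,\overline{w(h)}\,dh .
\]
It depends antilinearly on $w$. Substituting $hg$ for $h$ gives
\begin{equation}\label{equivariance}
g^*\Omega_w=\Omega_{\pi(g^{-1})w},\qquad
(g^*\Omega_w)_o(Y,Y')=\langle\pi(g)p_V\omega(Y,Y'),w\rangle .
\end{equation}
So by Theorem \ref{decay} there is a constant $C_0$, independent of $w$, with
\begin{equation}\label{omegadecay}
|\Omega_w|(x)\leq C_0\|w\|_*\,e^{-\epsilon d(o,x)}\qquad(x\in X).
\end{equation}
In particular $\Omega_w$ is integrable over each flat of dimension two.

\subsection{Vanishing of the Flux}

\begin{proposition}\label{zeroflux}
Suppose that $r=2$ and that $[\omega]$ is isoperimetric. Then
$\int_F\Omega_w=0$ for every flat $F$ and every $w\in V^\infty$.
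\end{proposition}

Since $G$ is transitive on flats, \eqref{equivariance} allows us to assume that
$F=\exp(\mathfrak a)o$, with $\mathfrak a\subset\fp$ maximal abelian. Choose a
basis $H_1,H_2$ of $\mathfrak a$. Put $a_j=\exp H_j$ and $U_j=\pi(a_j)$. For
$n\in\Z^2$ write $a^n=a_1^{n_1}a_2^{n_2}$ and $U^n=\pi(a^n)$. Let $e_j$ be the
segment from $o$ to $a_jo$, and let $Q\subset F$ be the parallelogram spanned by
$e_1,e_2$. Define a smooth function on $\Gamma\bs G$ by
\[
q(h)=\int_{hQ}\tilde\omega .
\]

\begin{lemma}\label{coboundary}
There are $u_1,u_2\in L^2(\Gamma\bs G)$ with
$q=(U_1-1)u_2-(U_2-1)u_1$.
\end{lemma}

\begin{proof}
Take $\beta$ and $m$ from Lemma \ref{maximizing}, and set
\[
b_j(h)=\int_{he_j}\beta-m(ha_jo)+m(ho)\qquad(h\in G).
\]
These are bounded continuous functions on $G$. Write $(R_jb)(h)=b(ha_j)$. By
Stokes' theorem on $hQ$, in which the terms involving $m$ cancel,
\begin{equation}\label{stokes}
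q=(R_1-1)b_2-(R_2-1)b_1 .
\end{equation}
The functions $b_j$ need not be $\Gamma$-invariant. We repair this by the usual
averaging over an amenable subgroup (compare \cite[Section 4.3]{zimmer}).

Choose a Borel fundamental domain for the left action of $\Gamma$ on $G$, and
let $\gamma(h)\in\Gamma$ be the element that moves $h$ into it. Then
$\gamma(\gamma_0h)=\gamma(h)\gamma_0^{-1}$ for $\gamma_0\in\Gamma$. Let
$I_T=\{0,\dots,T-1\}^2$. For a bounded Borel function $b$ on $G$, put
\[
(E_Tb)(h)=\frac1{T^2}\sum_{n\in I_T}b\bigl(\gamma(ha^n)h\bigr).
\]
The function $E_Tb$ is $\Gamma$-invariant and bounded by $\|b\|_\infty$. It
equals $b$ if $b$ is $\Gamma$-invariant. Both $E_TR_jb$ and $U_jE_Tb$, evaluated
at $h$, are averages of the numbers $b(\gamma(ha^n)ha_j)$. The first average is
over $I_T$ and the second is over a unit translate of $I_T$. So they differ by
at most $2\|b\|_\infty/T$. Applying $E_T$ to \eqref{stokes} gives
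\[
q=(U_1-1)E_Tb_2-(U_2-1)E_Tb_1+O(1/T).
\]
Let $u_1,u_2$ be weak limits in $L^2(\Gamma\bs G)$ of $E_Tb_1,E_Tb_2$ along a
subsequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zeroflux}]
Let $v=p_Vq\in V^\infty$. The parallelograms $a^nQ$ tile $F$, and the integral
of $h^*\tilde\omega$ over $a^nQ$ is $q(ha^n)$. Hence
\[
\int_F\Omega_w=\sum_{n\in\Z^2}\langle U^nv,w\rangle .
\]
The sum converges absolutely, by Theorem \ref{decay}. Put
$\Sigma_T=\sum_{n\in I_T}U^n$. Then
\[
\frac{\langle\Sigma_Tv,\Sigma_Tw\rangle}{T^2}
=\sum_{|n_1|,|n_2|<T}\Bigl(1-\frac{|n_1|}T\Bigr)\Bigl(1-\frac{|n_2|}T\Bigr)
\langle U^nv,w\rangle\ \longrightarrow\ \int_F\Omega_w .
\]
The same identity with $w$ in place of $v$ shows that $\|\Sigma_Tw\|=O(T)$. It
remains to show that $\|\Sigma_Tv\|=o(T)$.

Let $v_j=p_Vu_j$, with $u_j$ as in Lemma \ref{coboundary}. The sum telescopes:
\[
\Sigma_Tv=(U_1^T-1)\sum_{k=0}^{T-1}U_2^kv_2-(U_2^T-1)\sum_{k=0}^{T-1}U_1^kv_1 .
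\]
Neither $U_1$ nor $U_2$ fixes a nonzero vector of $V$. By the mean ergodic
theorem, both sums on the right have norm $o(T)$.
\end{proof}

\begin{note}
Sums of correlations over a whole orbit appear as obstructions to solving
cohomological equations in \cite{ks,kk}. The next section shows that here they
are the only obstruction to the exactness of $\omega$ modulo invariant forms.
\end{note}

\section{Primitives From the Tits Building}\label{building}

No lattice is involved in this section. Fix $\epsilon>0$.

\begin{definition}
Let $\mathcal D$ be the space of smooth closed complex $2$-forms $\Omega$ on $X$
such that
\[
N(\Omega)=\sup_{x\in X}e^{\epsilon d(o,x)}|\Omega|(x)<\infty
\]
and, if $r=2$, such that $\int_F\Omega=0$ for every flat $F$. This space is
invariant under $G$.
\end{definition}

\begin{proposition}\label{primitive}
There is a linear map $A$ from $\mathcal D$ to the continuous $1$-forms on $X$
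with the following properties:
\begin{enumerate}
\item $\int_{\partial D}A\Omega=\int_D\Omega$ for every smooth disc $D$;
\item $A(g^*\Omega)=g^*(A\Omega)$ for all $g\in G$;
\item $|A\Omega|(o)\leq C_1N(\Omega)$, where $C_1$ does not depend on $\Omega$.
\end{enumerate}
\end{proposition}

We first construct one primitive for each vertex of $\Delta$, by the method
that \cite{gromov1} uses in negative curvature. We then compare these
primitives along edges. The Solomon--Tits theorem plays a similar role in
Monod's work on bounded cohomology \cite{monod}.

\subsection{Rays and Sectors}
For a vertex $v$ of $\Delta$, let $\xi_v$ be the unit vector field pointing
towards $v$, and let $\phi^v_t$ be its flow. The field is smooth, and
$\xi_{kv}=k_*\xi_v$ for $k\in K$. The distance between asymptotic rays is
nonincreasing, so $\phi^v_t$ is $1$-Lipschitz for $t\geq0$. For
$\Omega\in\mathcal D$ define
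\[
\alpha_v=-\int_0^\infty(\phi^v_t)^*\iota_{\xi_v}\Omega\,dt .
\]
At $x$, the integrand has norm at most
$N(\Omega)e^{\epsilon d(o,x)}e^{-\epsilon t}$. So $\alpha_v(x)$ is jointly
continuous in $(v,x)$, and
\begin{equation}\label{alphabound}
|\alpha_v|(o)\leq N(\Omega)/\epsilon .
\end{equation}
By Cartan's formula, the integral truncated at time $T$ is a primitive of
$\Omega-(\phi^v_T)^*\Omega$. Letting $T\to\infty$ gives
\begin{equation}\label{alphastokes}
\int_{\partial D}\alpha_v=\int_D\Omega
\end{equation}
for every smooth disc $D$.

Now let $(v,v')$ be an oriented edge of $\Delta$. Each $x$ lies in a flat with
$v$ and $v'$ in its boundary, and the two flows act on that flat by
translations. So the flows commute. Since the angle between $v$ and $v'$ is at
most $\pi/2$, we have $d(x,\phi^v_s\phi^{v'}_tx)\geq(s+t)/2$ for $s,t\geq0$.
Define
\[
S(v,v')(x)=\int_0^\infty\!\!\int_0^\infty
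\Omega(\xi_v,\xi_{v'})\bigl(\phi^v_s\phi^{v'}_tx\bigr)\,ds\,dt .
\]
This is the integral of $\Omega$ over the oriented flat sector with tip $x$
spanned by $v$ and $v'$. It is antisymmetric in $(v,v')$ and jointly continuous
in the edge and the point. Also
\begin{equation}\label{sbound}
|S(v,v')(o)|\leq4N(\Omega)/\epsilon^2 .
\end{equation}

\begin{lemma}\label{edge}
The function $S(v,v')$ is of class $C^1$, and
$dS(v,v')=\alpha_v-\alpha_{v'}$.
\end{lemma}

\begin{proof}
Write $\xi,\xi'$ for the two fields and $\phi,\phi'$ for their flows. Since
$d\Omega=0$ and $[\xi,\xi']=0$, Cartan's formula gives
\[
d(\iota_{\xi'}\iota_\xi\Omega)
=L_{\xi'}\iota_\xi\Omega-\iota_{\xi'}L_\xi\Omega
=L_{\xi'}\iota_\xi\Omega-L_\xi\iota_{\xi'}\Omega .
\]
Let $S_T$ be the integral defining $S(v,v')$, restricted to $[0,T]^2$. It is a
smooth function, and
\[
dS_T=\int_0^T\phi_s^*\bigl(\phi_T'^*\iota_\xi\Omega-\iota_\xi\Omega\bigr)ds
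-\int_0^T\phi_t'^*\bigl(\phi_T^*\iota_{\xi'}\Omega-\iota_{\xi'}\Omega\bigr)dt .
\]
The terms containing $\phi_T^*$ or $\phi_T'^*$ are $O(e^{-\epsilon T/2})$,
locally uniformly on $X$. So $S_T\to S(v,v')$ and
$dS_T\to\alpha_v-\alpha_{v'}$ locally uniformly.
\end{proof}

\subsection{Cycles}

\begin{lemma}\label{cycles}
The sum of the functions $S(v,v')$ around any closed edge path in $\Delta$ is
zero.
\end{lemma}

\begin{proof}
By Lemma \ref{edge} the sum is a constant function, so we may evaluate it at a
point of our choice. By Theorem \ref{st} there are two kinds of cycle to
consider.

Suppose that $r=2$ and the cycle is the boundary of a flat $F$. At a point
$x\in F$ the sectors tile $F$, with coherent orientations. The sum is
$\pm\int_F\Omega$, which is zero by the definition of $\mathcal D$.

Suppose that $r\geq3$ and the cycle bounds a $2$-simplex. At any point $x$ the
three sectors bound a Euclidean simplicial cone of dimension three. Apply
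Stokes' theorem to the part of the cone within distance $T$ of $x$. The
spherical face contributes $O(T^2e^{-\epsilon T})$, so the sum is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{primitive}]
For any two vertices $v,v'$, let $f(v,v')$ be the sum of $S$ along an edge path
from $v$ to $v'$. By Lemma \ref{cycles} this does not depend on the path. Thus
\begin{equation}\label{cocycle}
f(v,v'')=f(v,v')+f(v',v''),\qquad df(v,v')=\alpha_v-\alpha_{v'} .
\end{equation}
The path can be chosen of uniformly bounded length. So by \eqref{sbound},
$|f(v,v')(o)|$ is at most a fixed multiple of $N(\Omega)$.

Moreover $f(v,v')(x)$ is jointly continuous in $(v,v',x)$. To see this, take a
convergent sequence of pairs of vertices and join each pair by a path of bounded
length. The set of edges is compact, so every subsequence has a further
subsequence along which these paths converge to an edge path. Now use the
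continuity of $S$.

Fix a $G$-orbit $O$ of vertices. For $x\in X$ let $\nu_x$ be the probability
measure on $O$ that is invariant under the stabilizer of $x$. Then
$\nu_{gx}=g_*\nu_x$, and $\nu_x=J(x,\cdot)\nu_o$ for a smooth function $J$ on
$X\times O$. For each vertex $v$ put
\[
\Phi_v(x)=\int_Of(v,v')(x)\,J(x,v')\,d\nu_o(v').
\]
The integrand and its differential in $x$ are jointly continuous, so $\Phi_v$ is
of class $C^1$. By \eqref{cocycle}, $\Phi_v-\Phi_{v'}=f(v,v')$. Therefore
\[
A\Omega=\alpha_v-d\Phi_v
\]
\emph{does not depend on $v$}.

The map $A$ is linear, and (1) follows from \eqref{alphastokes}. If $\Omega$ is
replaced by $g^*\Omega$, then $\alpha_v$ is replaced by $g^*\alpha_{gv}$ and
$\Phi_v$ by $\Phi_{gv}\circ g$. This gives (2). Finally, at $o$ we have
\[
d\Phi_v=\int_O\bigl(\alpha_v-\alpha_{v'}+f(v,v')\,d_xJ(o,v')\bigr)d\nu_o(v'),
\]
so (3) follows from \eqref{alphabound} and the bound on $f$.
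\end{proof}

\section{Proof of Theorem \ref{main1}}\label{proof1}

The theorem will follow from a slightly stronger statement.

\begin{theorem}\label{harmonic}
Let $X$ be of noncompact type and rank at least two, and let $\Gamma<G$ be a
torsion-free irreducible uniform lattice. If $\omega$ is a harmonic $2$-form on
$\Gamma\bs X$ and $[\omega]$ is isoperimetric, then $\tilde\omega$ is
$G$-invariant.
\end{theorem}

\begin{proof}
Let $Y_1,\dots,Y_d$ be an orthonormal basis of $\fp$. Fix an irreducible summand
$V$ orthogonal to the constants, and put $w_{ij}=p_V\omega(Y_i,Y_j)$. It
suffices to show that $w_{ij}=0$ for every such $V$. For then all the functions
$\omega(Y_i,Y_j)$ are constant, which means that $\tilde\omega$ is invariant.

For $Y\in\fp$, the transvections $\exp(tY)$ induce parallel transport along the
geodesic $\exp(tY)o$. So the condition that $\omega$ is coclosed reads
$\sum_i\pi(Y_i)\omega(Y_i,Y_j)=0$. Projecting to $V$, we get
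\begin{equation}\label{coclosed}
\sum_i\pi(Y_i)w_{ij}=0\qquad(1\leq j\leq d).
\end{equation}

By \eqref{omegadecay} and Proposition \ref{zeroflux}, $\Omega_w\in\mathcal D$
for all $w\in V^\infty$. For $Y\in\fp$ define
\[
\eta_Y(w)=(A\Omega_w)_o(Y).
\]
By \eqref{omegadecay} and Proposition \ref{primitive}(3), $\eta_Y$ is a
continuous antilinear functional on $V^\infty$.

Let $\theta$ be the pullback of $A\Omega_w$ to $G$. It vanishes on the
left-invariant fields from $\fk$. By \eqref{equivariance} and Proposition
\ref{primitive}(2), its value on the left-invariant field $Y\in\fp$ is
\[
\theta(Y)(g)=\eta_Y\bigl(\pi(g^{-1})w\bigr).
\]
The orbit map of $w$ is smooth as a map into $V^\infty$. So $A\Omega_w$ is
smooth, and $d(A\Omega_w)=\Omega_w$ by Proposition \ref{primitive}(1). Since
$[\fp,\fp]\subset\fk$, evaluating $d\theta$ at the identity gives
\[
\langle\omega(Y,Y'),w\rangle=(\Omega_w)_o(Y,Y')
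=-\eta_{Y'}\bigl(\pi(Y)w\bigr)+\eta_Y\bigl(\pi(Y')w\bigr).
\]
Take $Y=Y_i$, $Y'=Y_j$ and $w=w_{ij}$, and sum over $i$ and $j$. Using
$w_{ij}=-w_{ji}$ and \eqref{coclosed}, we obtain
\[
\sum_{i,j}\|w_{ij}\|^2
=-2\sum_j\eta_{Y_j}\Bigl(\sum_i\pi(Y_i)w_{ij}\Bigr)=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose first that $M=\Gamma\bs X$ is irreducible of rank at least two. A \db\
class is isoperimetric, so its harmonic representative is invariant by Theorem
\ref{harmonic}. Conversely, invariant classes are bounded \cite{dupont}, and
hence \db. So on $M$ the isoperimetric, \db, bounded and invariant classes
coincide.

In general, a finite cover of $M$ is diffeomorphic to a product of circles and
irreducible closed locally symmetric spaces of noncompact type. For this we
split off the Euclidean factor by \cite{eberlein1}, and decompose the remaining
lattice by \cite[Theorem 5.22]{raghunathan}. By Lemma \ref{products} and
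transfer, it is enough to show that isoperimetric classes are bounded on each
factor. A circle has no cohomology in degree two. A factor of rank one is
negatively curved, so its geodesic triangles have bounded area and all its
degree two classes are bounded. The remaining factors were treated above.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{proof2}

We need the following result, quoted in the case of a Euclidean factor.

\begin{theorem}[Kleiner--Leeb {\cite[Theorem 1.1]{kl}}]\label{klthm}
Let $X$ be a symmetric space of noncompact type, and let $\Lambda$ be a finitely
generated group quasi-isometric to $X\times\R^n$. There is an exact sequence
$1\to H\to\Lambda\to L\to1$, in which $H$ is finitely generated,
quasi-isometric to $\R^n$ and undistorted in $\Lambda$, and $L$ is a uniform
lattice in the isometry group of $X$ (with its factors suitably scaled).
\end{theorem}

For a $2$-form $\kappa$ on $X$ and isometries $g,g'$, let
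$\sigma_\kappa(g,g')$ be the integral of $\kappa$ over the geodesic triangle
with vertices $o,go,gg'o$. If $\kappa$ is closed and invariant under a group of
isometries, then $\sigma_\kappa$ is a cocycle on that group. For a torsion-free
uniform lattice $\Gamma$, the map $\omega\mapsto\sigma_{\tilde\omega}$ induces
the isomorphism $H^2(\Gamma\bs X;\R)\cong H^2(\Gamma;\R)$.

\begin{lemma}\label{undistorted}
Let $\Gamma<G$ be a torsion-free uniform lattice, and let
$1\to\Z^n\to E\to\Gamma\to1$ be a central extension with undistorted kernel.
Then each coordinate of its class in $H^2(\Gamma;\R^n)$ is isoperimetric.
\end{lemma}

\begin{proof}
Let $\lambda:\Z^n\to\Z$ be a coordinate function, and let $\omega$ represent the
corresponding real class. Then $\lambda$ extends to a homomorphism, covering the
identity of $\Gamma$, from $E$ to the extension $\R\times\Gamma$ defined by
$\sigma=\sigma_{\tilde\omega}$.

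A loop of length $\ell$ in $X$ bounds a disc of area at most $\ell^2$. So we need
only consider loops $c$ of length $\ell\geq1$. Cut $c$ into $k\leq2\ell$ arcs of
length at most $1$, and move the division points a bounded distance to orbit
points $\gamma_0o,\dots,\gamma_ko$, with $\gamma_k=\gamma_0$. After translating,
we may assume that $\gamma_0=1$. The geodesic polygon $c'$ through these points
satisfies $\flux(c)=\flux(c')+O(k)$, and the elements
$s_i=\gamma_{i-1}^{-1}\gamma_i$ lie in a fixed finite set.

Choose a lift $\tilde s\in E$ of each element $s$ of that set, and let $(t_s,s)$
be its image in $\R\times\Gamma$. The product $z=\tilde s_1\cdots\tilde s_k$
lies in $\Z^n$, and
\[
\lambda(z)=\sum_it_{s_i}+\sum_i\sigma(\gamma_{i-1},s_i)=O(k)+\flux(c').
\]
Since $\Z^n$ is undistorted, $\lambda(z)=O(k)$. So $\flux(c)=O(\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We first reduce to a central extension; such a reduction also appears in
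\cite{kl}. Take $H$ and $L$ from Theorem \ref{klthm}. Being quasi-isometric to
$\R^n$, the group $H$ has a characteristic subgroup $H_0\cong\Z^n$ of finite
index \cite{gromov0,pansu}. For $g\in\Lambda$ and $h\in H_0$, the word lengths in
$\Lambda$ of $h^k$ and $gh^kg^{-1}$ differ by at most $2|g|$. Divide by $k$ and
let $k\to\infty$. Since $H_0$ is undistorted, we find that
$\|ghg^{-1}\|\leq C\|h\|$ for a norm on $\Z^n$ and a constant $C$ independent of
$g$. So $\Lambda$ acts on $H_0$ through a finite group.

Choose a finite index subgroup $\Lambda_1$ that contains and centralizes $H_0$,
and whose image $\Gamma$ in $L$ is a product of torsion-free irreducible uniform
lattices in factors of $G$. The centre of $H_1=H\cap\Lambda_1$ has finite index.
So the torsion elements of $H_1$ form a finite characteristic subgroup $\Theta$,
and $H_1/\Theta\cong\Z^n$. The group $\Lambda_1$ acts trivially on a finite
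index subgroup of $H_1/\Theta$, and hence on all of it. Thus
$E=\Lambda_1/\Theta$ is a central extension of $\Gamma$ by an undistorted
$\Z^n$.

Each irreducible factor of $\Gamma$ has rank at least two. By Lemma
\ref{undistorted}, Lemma \ref{products} and Theorem \ref{harmonic}, the real
class of $E$ is represented by a $G$-invariant $\R^n$-valued $2$-form $\kappa$.
The cocycle $\sigma_\kappa$ is smooth on $G\times G$. It makes $\R^n\times G$
into a connected Lie group $\hat G$, which is a central extension of $G$. Since
the classes agree on $\Gamma$, there is an embedding $E\to\hat G$ that extends
$\Z^n\subset\R^n$ and covers $\Gamma\subset G$. Its image meets $\R^n$ in $\Z^n$
and projects onto $\Gamma$, so it is a uniform lattice.

If $X$ has no Hermitian factor, then $\kappa=0$ and $E\leq\R^n\times\Gamma$. Let
$p:E\to\R^n$ be the projection. The finitely generated group $p(E)$ has a finite
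index subgroup of the form $\Z^n\oplus B$. Its preimage in $E$ is
$\Z^n\times p^{-1}(B)$, and $p^{-1}(B)$ maps isomorphically onto a finite index
subgroup of $\Gamma$. We shrink $\Lambda_1$ accordingly.
\end{proof}

\part{Manifolds of Nonpositive Curvature}

\section{A Four-Dimensional Graph Manifold}\label{manifold}

\subsection{The Pieces}
Let $P$ be a pair of pants with a smooth metric of nonpositive curvature in
which each boundary circle has length $\sqrt3/2$ and a flat product collar of
width $\rho>0$. To obtain one, start with a hyperbolic pair of pants with three
geodesic boundary circles of equal length. Near the boundary the metric is
$dt^2+\cosh^2t\,ds^2$. Replace $\cosh t$ by a positive convex function that is
constant near $t=0$ and equals $\cosh t$ at the inner end of the collar, and
rescale. Write $\pi_1P=\langle c_1,c_2,c_3\mid c_1c_2c_3\rangle$, where the
$c_i$ are the oriented boundary classes.

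Let $u_1,u_2,u_3\in\R^2$ be unit vectors with sum zero, so that
$\langle u_i,u_j\rangle=-1/2$ for $i\neq j$. Let $u_i^\perp$ be the rotation of
$u_i$ through $\pi/2$. Let $T^2$ be the quotient of $\R^2$ by the hexagonal
lattice that the $u_i$ generate. We let $c_i$ act on $T^2$ as translation by
$u_i/2$. This respects the relation, so we can form
\[
N=(\tilde P\times T^2)/\pi_1P .
\]
The manifold $N$ is locally a Riemannian product, so it has nonpositive
curvature. Its three boundary components are flat $3$-tori with product collars.

On the universal cover of the $i$-th boundary component we use coordinates
$x=\langle z,u_i\rangle$ and $y=\langle z,u_i^\perp\rangle$, where $z\in\R^2$,
together with arclength $s$ along the boundary of $\tilde P$. In these
coordinates the component is the quotient of $\R^3$ by the lattice generated by
\[
(1,0,0),\qquad(\tfrac12,\tfrac{\sqrt3}2,0),\qquad(\tfrac12,0,\tfrac{\sqrt3}2).
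\]
So $\tau(x,y,s)=(x,s,y)$ induces an isometry of it.

\subsection{The Manifold and the Class}
Take two copies $N^-,N^+$ of $N$. For $i=1,2,3$, glue the $i$-th boundary
component of $N^-$ to that of $N^+$ by $\tau$. The result is a closed
$4$-manifold $M$ with a smooth metric of nonpositive curvature. The collars form
three flat \emph{necks} $T^3\times(-\rho,\rho)$. We let the last coordinate $t$
increase towards $N^+$. The closed form $dx$ is well defined on each neck.

Choose a smooth function $\psi(t)$ with $\psi=0$ for $t\leq-\rho/2$ and $\psi=1$
for $t\geq\rho/2$. Define a closed $2$-form on $M$ by
\[
\omega=d\psi\wedge dx\ \text{ on the first neck},\qquad
\omega=0\ \text{ elsewhere}.
\]

\begin{lemma}\label{unbounded}
The class $[\omega]$ is not bounded.
\end{lemma}

\begin{proof}
Let $k\geq1$. Choose a torus fibre in each of $N^\pm$, away from the necks.
Since $ku_1+ku_2+ku_3=0$, each of the two fibres receives a map of a pair of
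pants whose boundary loops represent $ku_1,ku_2,ku_3$. Slide the $i$-th loop
through fibres to the end of the $i$-th neck. There it represents the lattice
vector $(k,0,0)$, whichever side it came from. So the two $i$-th loops are
joined by an annulus that crosses the $i$-th neck once and avoids the other
necks.

The two pairs of pants and the three annuli give a map $f_k:\Sigma\to M$ of the
closed oriented surface of genus two. Only the first annulus meets the support
of $\omega$, and $\int_\Sigma f_k^*\omega=\pm k$. On the other hand, a bounded
cocycle takes bounded values on the images of a fixed fundamental cycle of
$\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{main3}}\label{proof3}

Let $\hat P$ be $P$ with each collar prolonged outwards by $\rho$, so that its
collars have width $2\rho$. Let $\mathcal P$ be its universal cover.

\begin{lemma}\label{pants}
There is a constant $D$ with the following property. For each boundary line $L$
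of $\mathcal P$, with arclength coordinate $s$, there is a smooth function $k_L$
on $\mathcal P$ such that
\begin{enumerate}
\item $|dk_L|\leq D$;
\item $|k_L-s|\leq D$ on the collar of $L$;
\item $k_L$ varies by at most $D$ on the collar of each other boundary line.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\hat P$ an auxiliary hyperbolic metric with geodesic boundary and the same
arclength on the boundary. The two lifted metrics are bi-Lipschitz equivalent.
Let $k_L$ be the hyperbolic nearest point projection to $L$, followed by $s$.
This function is smooth and Lipschitz, and it equals $s$ on $L$. That gives (1)
and (2). The other boundary lines are geodesics whose distance from $L$ has a
uniform positive lower bound. Their projections to $L$ therefore have uniformly
bounded diameter, which gives (3).
\end{proof}

\begin{proposition}\label{hasprimitive}
The class $[\omega]$ is \db.
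\end{proposition}

\begin{proof}
By a \emph{block} we mean a lift of $N^-$ or $N^+$ to $\tilde M$, together with
the whole of each adjacent lifted neck. A block is isometric to
$\mathcal P\times\R^2$. Adjacent blocks overlap in a lifted neck
$\R^3\times(-\rho,\rho)$, and the adjacency graph of the blocks is a tree. A
lifted neck $W$ has a \emph{type} $1$, $2$ or $3$, and coordinates $(x,y,s,t)$
defined up to translation in $(x,y,s)$. Put $\theta_W=1$ if $W$ has type $1$,
and $\theta_W=0$ otherwise.

We construct a smooth function $h_B$ on each block $B$, so that the $dh_B$ are
uniformly bounded and the functions
\begin{equation}\label{jump}
g_W=h_{B^+}-h_{B^-}-\theta_Wx
\end{equation}
are uniformly bounded on the necks. Here $B^\pm$ is the block containing $W$
that lifts $N^\pm$.

\emph{The functions.} Choose a root block, and put $h_B=0$ and $a_B=b_B=0$
there. Any other block $B$ has an \emph{entry neck}, leading towards the root.
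Let $i$ be its type and $L$ the corresponding boundary line of $\mathcal P$. We
shall take
\[
h_B(p,z)=a_B\langle z,u_i\rangle+b_Bk_L(p)+c_B
\qquad(p\in\mathcal P,\ z\in\R^2)
\]
for suitable real constants $a_B,b_B,c_B$.

Suppose that $h_B$ is defined. Let $W$ be a neck of $B$ other than the entry
neck, let $j$ be its type, and let $B'$ be the block beyond it. If $B$ is the
root, take $i=j$ in the formulas below. Use the coordinates on $W$ that come
from $B$. By Lemma \ref{pants}(3), the function $h_B$ is within $D|b_B|$ of
\[
a_B\langle u_i,u_j\rangle\,x+a_B\langle u_i,u_j^\perp\rangle\,y+\text{constant}
\]
on $W$. Seen from $B'$, the coordinate $x$ is still the fibre coordinate in the
direction $u_j$. Because of the gluing map $\tau$, the coordinate $y$ is now
arclength along the entry line. We set
\begin{equation}\label{recursion}
a_{B'}=a_B\langle u_i,u_j\rangle+\delta_W,\qquad
b_{B'}=a_B\langle u_i,u_j^\perp\rangle ,
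\end{equation}
where $\delta_W=\theta_W$ if $B$ lifts $N^-$ and $\delta_W=-\theta_W$ if $B$
lifts $N^+$. By Lemma \ref{pants}(2), we can choose $c_{B'}$ so that
\[
|g_W|\leq D(|b_B|+|b_{B'}|)\quad\text{on }W.
\]

\emph{The bounds.} We claim that $|a_B|\leq2$ for all $B$. Follow a path in the
tree away from the root, and divide the necks that it crosses into maximal runs
of equal type. By \eqref{recursion}, the coefficient $a$ is multiplied by $-1/2$
when a new run begins, and by $1$ within a run. At each step the term $\delta_W$
is then added. The blocks alternately lift $N^-$ and $N^+$. So within a run the
terms $\delta_W$ either all vanish or alternate between $1$ and $-1$, and their
partial sums have absolute value at most $1$. If $|a|\leq2$ just before a run,
then $|a|\leq\frac12\cdot2+1=2$ throughout it. This proves the claim.

It follows that $|b_B|\leq2$ for all $B$. Hence $|dh_B|\leq2+2D$ and
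$|g_W|\leq4D$, and $dg_W$ is uniformly bounded as well.

\emph{The primitive.} Define $\alpha=dh_B$ on the part of $B$ outside the necks.
On a neck $W$ define
\[
\alpha=d\bigl(h_{B^-}+\psi g_W\bigr)+\theta_W\psi\,dx .
\]
By \eqref{jump}, this equals $dh_{B^-}$ where $\psi=0$ and $dh_{B^+}$ where
$\psi=1$. So $\alpha$ is a smooth $1$-form on $\tilde M$. It is bounded by the
estimates above. Its differential is $\theta_W\,d\psi\wedge dx$ on each neck and
zero elsewhere, so $d\alpha=\tilde\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
For $n=4$, combine Lemma \ref{unbounded} with Proposition \ref{hasprimitive}.
For $n>4$, pull $[\omega]$ back to the product of $M$ with a flat torus of
dimension $n-4$. The pullback is \db. It is not bounded, because its restriction
to a slice is $[\omega]$.
\end{proof}

\end{document}
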